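\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Atmospheres of expanding vortices:\\ superpolynomial gradient growth for smooth, compactly supported vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Euler equations in the plane with smooth, compactly supported vorticity, the fastest known growth of the vorticity gradient is slightly more than linear. We show that no polynomial bound holds in this class: for some $\omega_0\in C_c^\infty(\R^2)$, the gradient exceeds $\exp(t^{1/15})$ along a sequence of times tending to infinity. The proof uses the atmosphere of a self-similarly expanding system of vortices, that is, the irrotational fluid which the system carries along. We construct pockets of this atmosphere in which the strain cancels. A weak vortex stored in such a pocket later evolves almost in isolation and creates very small scales. Each step of the construction also produces a pocket for the next step.
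\end{abstract}

\maketitle

\section{Introduction}

\textit{Small-scale creation} in a two-dimensional ideal fluid is usually measured by the vorticity gradient. The vorticity $\omega$ stays bounded, while $\|\nabla\omega(t)\|_{L^\infty}$ may grow at most double exponentially. In the most classical setting, smooth and compactly supported vorticity in the whole plane, the known examples are very far from this bound. In this paper we ask \textit{whether such a flow can create small scales faster than every power of time}.

\medskip
When the fluid has a wall, the double exponential rate is attained, as shown by Kiselev \& \v Sver\'ak \cite{KS} in a disc and by Zlato\v s \cite{Z2} in the half plane. On the torus, Denisov obtained superlinear growth for smooth data \cite{D1} and double exponential growth over long finite intervals \cite{D2}. Zlato\v s \cite{Z1} obtained exponential growth there for $C^{1,\alpha}$ data. For generic small-scale creation we refer to Alazard \& Said \cite{AS}.

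\medskip
In the plane, Chen \& Zhang \cite{CZ} recently exceeded any prescribed subexponential rate with data lying in every Sobolev space, and reached the double exponential rate with bounded vorticity whose velocity may grow at infinity. Neither statement concerns compactly supported data. For $\omega_0\in C_c^\infty(\R^2)$, Choi \& Jeong \cite{CJ} proved linear growth. The best result known to us is that of Jeong, Yao \& Zhou \cite{JYZ}, whose solutions satisfy
$$\int_0^\infty\|\nabla\omega(t)\|_{L^\infty}^{-1}\,dt<\infty,\qquad\text{and hence}\qquad\limsup_{t\to\infty}\frac{\|\nabla\omega(t)\|_{L^\infty}}{t\log t}=\infty .$$
We answer the question above affirmatively, with a stretched exponential rate.

\begin{thm}\label{thm:main}
There exist $\omega_0\in C_c^\infty(\R^2)$, times $t_n\to\infty$ and points $x_n,y_n\in\R^2$ such that the Euler solution with initial vorticity $\omega_0$ satisfies
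$$|\omega(t_n,x_n)-\omega(t_n,y_n)|\geq t_n^{-2},\qquad |x_n-y_n|\leq\exp(-n\,t_n^{1/15}).$$
In particular,
$$\limsup_{t\to\infty}\ e^{-t^{1/15}}\|\nabla\omega(t)\|_{L^\infty}=\infty,$$
and the same holds for $\|\omega(t)\|_{C^\alpha}$ with any $\alpha>0$.
\end{thm}

Our starting point is the work of Choi, Jeong \& Sim \cite{CJS} on the \textbf{vortex atmosphere}, the irrotational fluid that accompanies a traveling vortex. They identify it with the particles that remain bounded in the frame of the vortex, and they determine its geometry by comparing the velocity of the fluid with that of the frame. We apply this idea to vortices which spiral apart like $\sqrt t$. In their frame, an elliptic point at which the two velocities agree holds on to the surrounding fluid forever. We call such a point a \textbf{pocket}. The paper is organized as follows.

\begin{itemize}
\item \textbf{Section~\ref{sec:setting}}: Blobs, spirals, clusters and pockets.
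\item \textbf{Section~\ref{sec:point}}: Atmospheres of expanding point vortices.
\begin{itemize}
\item A first pocket: Proposition~\ref{prop:triple}
\item A new pocket together with a strain-free one: Proposition~\ref{prop:module}
\end{itemize}
\item \textbf{Section~\ref{sec:euler}}: Atmospheres of expanding Euler flows.
\begin{itemize}
\item Persistence for all time: Proposition~\ref{prop:persist}
\item Weak vorticity stored in a pocket: Lemma~\ref{lem:passenger}
\end{itemize}
\item \textbf{Section~\ref{sec:eye}}: Small scales near an almost isolated vortex (Proposition~\ref{prop:eye}).
\item \textbf{Section~\ref{sec:proof}}: Proof of Theorem~\ref{thm:main}.
\item \textbf{Section~\ref{sec:open}}: Open problems.
\end{itemize}

\subsection{The mechanism and its origins}

We combine infinitely many episodes of growth, each of finite duration. Without compact support, one can separate the pieces responsible for the episodes by placing them far apart, as in the ill-posedness theory of Bourgain \& Li \cite{BL}. Here all pieces start in one bounded set. Smoothness forces the later pieces to be very weak, and a piece of amplitude $A$ begins to act only at time $1/A$. Until then it must not be deformed too much by the earlier pieces, whose detailed motion we cannot follow.

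\medskip
Expansion solves this problem. A one-signed blob in an expanding system stays within a radius $O(t^{3/10})\ll\sqrt t$, whatever happens inside it. This was discovered by Zbarsky \cite{Zb} for three blobs. Our Lemma~\ref{lem:confine} adapts his corrected moments, together with the moment estimates of Iftimie, Sideris \& Gamblin \cite{ISG}. Consequently the pockets of the system stay clean, and the fluid in them is deformed only by a bounded amount.

\medskip
The strain in a general pocket is of order $1/t$, which at time $1/A$ is as strong as the stored vorticity. The main new ingredient is a cluster of six vortices which, placed in a suitable pocket, creates two new pockets. In one of them the strain can be tuned to zero, and there we store a vortex carrying a small Kelvin wave \cite{K}. The hyperbolic point of its cat's eye produces the growth. The other pocket is used to repeat the construction.

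\section{Mathematical setting}\label{sec:setting}

We identify $\R^2$ with $\C$ and write the Euler equations as
\begin{equation}\label{eq:euler}
\partial_t\omega+u[\omega]\cdot\nabla\omega=0,\qquad u[\omega](x)=\frac1{2\pi}\int\frac{i(x-y)}{|x-y|^2}\,\omega(y)\,dy .
\end{equation}
We use the classical theory \cite{MB}. Bounded compactly supported data have unique global solutions, and H\"older regularity of every order persists. For data with uniformly bounded values and supports, the flow map on a bounded time interval depends continuously on the data in $L^1$. These facts remain true when a given divergence-free field, smooth in space, is added to the velocity. \textit{It will be convenient to prescribe the data at $t=1$.}

\subsection{Blobs}

\begin{defn}
A blob is a nonzero, compactly supported $C^1$ function $\omega$ of one sign. With $\mu=\omega/\int\omega$, its strength, center, radius and spread are
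$$\gamma=\frac1{2\pi}\int\omega,\quad z=\int x\mu,\quad R=\max_{x\in\supp\omega}|x-z|,\quad \cE=\iint\log\big(\|\mu\|_{L^\infty}^{1/2}|x-y|\big)\mu(x)\mu(y)\,dx\,dy.$$
\end{defn}

The spread is unchanged by dilations and by multiplication of $\omega$ by a constant.

\subsection{Spirals, clusters and pockets}

Let $\nu>0$ and $c=\frac12+i\nu$. Given a \textit{background} $s_0\in\C$ and real strengths $\gamma_1,\dots,\gamma_N$, we consider distinct points $\zeta_j\in\C$ satisfying
\begin{equation}\label{eq:config}
V(\zeta)=c\zeta,\qquad\text{where}\quad\overline{V_j(\zeta)}=s_0\zeta_j-i\sum_{k\neq j}\frac{\gamma_k}{\zeta_j-\zeta_k}.
\end{equation}
For $s_0=0$, this says that $t^c\zeta$ solves the point vortex system. We write $\cL=DV(\zeta)-c$, a real linear map of $\C^N$.

Members with $\gamma_j\neq0$ are \textit{vortices}, and members with $\gamma_j=0$ are \textit{pockets}. The \textit{strain} of a pocket $p$ is
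$$s=s_0+i\sum_{\gamma_k\neq0}\frac{\gamma_k}{(p-\zeta_k)^2}.$$
A pocket does not act on the other members, so it contributes the eigenvalues $-\frac12\pm\sqrt{|s|^2-\nu^2}$ to $\cL$. When $s_0=0$, the linearized flow about $t^cp$ is
\begin{equation}\label{eq:S}
\dot\xi=S(t)\xi:=\overline{s\,t^{-2c}\xi}.
\end{equation}
With $\xi=t^{i\nu}y$, this becomes $t\dot y=-i\nu y+\bar s\bar y$, which conserves $\nu|y|^2+\im(sy^2)$. Hence, \textit{if $|s|<\nu$, the propagator of \eqref{eq:S} between any two times is bounded in terms of $|s|/\nu$}. If $\frac12<|s|<\nu$, we say that $s$, or the pocket, has \textit{type}
$$G=1-\nu^{-1}\sqrt{|s|^2-1/4}.$$
We fix the interval of types $J=(0.46,0.6)$.

\begin{defn}
In both of the following notions, every pocket is required to satisfy $|s|<\nu$.

(i) A cluster is a solution of \eqref{eq:config} with $|s_0|<\nu$ and nonnegative strengths, not all zero, such that all eigenvalues of $\cL$ have real part less than $-2/5$.

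(ii) A spiral is a smooth family $\zeta(\nu)$ of solutions, for $\nu$ in an open interval, with $s_0=0$, at least three vortices, and fixed strengths satisfying
\begin{equation}\label{eq:virial}
\sum_{j<k}\gamma_j\gamma_k=0,
\end{equation}
such that $2N-2$ eigenvalues of $\cL$, counted with multiplicity, have real part less than $-2/5$.
\end{defn}

Summing \eqref{eq:config} with the weights $\gamma_j$ shows that a cluster has $\sum\gamma_j\zeta_j=0$. For a spiral, rotation invariance and differentiation in $\nu$ give
\begin{equation}\label{eq:jordan}
\cL(i\zeta)=0,\qquad \cL(\partial_\nu\zeta)=i\zeta ,
\end{equation}
which accounts for the remaining two eigenvalues. We label a spiral so that $\gamma_1\neq0$. By \eqref{eq:virial} we have $(\sum\gamma_j)^2=\sum\gamma_j^2>\gamma_1^2$, so $\sum_{j\neq1}\gamma_j\neq0$. Thus \eqref{eq:virial} can be solved for $\gamma_1$ when the other strengths change slightly.

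\subsection{Planting a cluster in a pocket}

Let $p$ be a pocket of $\zeta$, which is either a cluster or a spiral taken at $\nu=\nu_0$. Let $\xi$ be a cluster with the same $\nu$, with strengths $\gamma_j'$, whose background is the strain of $p$. We replace $p$ by new members $\zeta_j'$ of strengths $\eps\gamma_j'$. For a spiral we also change $\gamma_1$ by $O(\eps)$ to restore \eqref{eq:virial}. The \textit{scaled coordinates} of the enlarged system consist of the old members other than $p$, the point $Z=\sum\gamma_j'\zeta_j'/\sum\gamma_j'$ in place of $p$, and the vectors $(\zeta_j'-Z)/\sqrt\eps$.

\begin{lem}[Planting]\label{lem:plant}
For small $\eps>0$ there is a cluster, respectively a spiral defined near $\nu_0$, with the new strengths. In scaled coordinates, both $V$ and this solution are smooth in $\sqrt\eps$ up to $\eps=0$, where the solution is $(\zeta,\xi)$. As $\eps\to0$, the strains of the pockets converge to their values in $\zeta$ and $\xi$, and the spectral condition holds uniformly. The construction is continuous and uniform over compact continuous families.
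\end{lem}

\begin{proof}
The new members act on the old ones with a velocity $O(\eps)$, and their mutual interaction cancels in the equation for $Z$. The old velocity field enters the equations for $(\zeta'_j-Z)/\sqrt\eps$ through difference quotients. Hence $V$ is smooth in $\sqrt\eps$. At $\eps=0$ the system is triangular: the first block is the old system with $Z$ as the pocket, and the second is the cluster system on $\{\sum\gamma_j'\xi_j=0\}$, with the strain at $Z$ as background. If $\zeta$ is a cluster, both blocks are invertible and the implicit function theorem applies.

For a spiral we use the identity $\sum\gamma_j\zeta_j\overline{V_j}=-i\sum_{j<k}\gamma_j\gamma_k$, valid for arbitrary positions. Under \eqref{eq:virial} it gives
\begin{equation}\label{eq:coker}
\lambda_\zeta\big(V(\zeta)-c\zeta\big)=0,\qquad\text{where}\quad\lambda_\zeta(y)=\im\sum\gamma_j\overline{V_j(\zeta)}\,y_j .
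\end{equation}
By \eqref{eq:jordan} and \eqref{eq:coker}, the old operator $\cL$ has kernel $\R i\zeta$ and range $\ker\lambda_\zeta$. Choose $y$, supported on the old vortices, with $\lambda_\zeta(y)=1$. For the enlarged system, the implicit function theorem solves $V-c\zeta=by$ for the positions and $b\in\R$, once the rotation is fixed by a linear condition. Then \eqref{eq:coker} for the enlarged system forces $b=0$. The remaining assertions follow by continuity.
\end{proof}

\section{Atmospheres of expanding point vortices}\label{sec:point}

\subsection{A first pocket}

We begin with a classical expanding triple; see \cite{Aref}.

\begin{prop}\label{prop:triple}
There is a spiral, defined for all large $\nu$, with three vortices and one pocket of type in $J$.
\end{prop}

\begin{proof}
Place the strengths $2,2,-1$ at $-1$, $1$ and $\zeta_3=\sqrt3e^{i\alpha}$. A direct computation gives
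$$V_j=k\,(\zeta_j+\zeta_3/3),\qquad k=\frac{i}{1-e^{2i\alpha}/3}.$$
At $\alpha=\pi/2$ we have $k=3i/4$ and $\partial_\alpha\arg k=-1/2$. For $\alpha$ slightly above $\pi/2$, translate by $\zeta_3/3$ and dilate by $\sqrt{2\re k}$. This solves \eqref{eq:config} with $\nu=\frac12\tan\arg k$, which serves as a parameter and takes all large values.

Besides the double eigenvalue $0$, the operator $\cL$ of the triple has the eigenvalues $-c,-\bar c$, from translations. It has the eigenvalue $-1$, since $\cL\zeta=-\zeta-2\nu i\zeta$. Its trace is $-3$, so the sixth eigenvalue is also $-1$.

To find the pocket, return to $\alpha=\pi/2$ before normalization. The point $iy$ rotates with the triple if
$$g(y):=\frac{4y}{y^2+1}-\frac1{y-\sqrt3}=\frac34\Big(y+\frac1{\sqrt3}\Big).$$
The left side minus the right side is greater than $0.02$ at $y=-2.25$ and less than $-0.03$ at $y=-2.2$. Between these values $0.37<|g'|<0.39$. So there is such a point with $|s|/|k|=\frac43|g'|\in(0.49,0.52)$. Since this ratio differs from $1$, the point is nondegenerate and persists for nearby $\alpha$. As $\nu\to\infty$, its type tends to $1-|s|/|k|\in J$.
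\end{proof}

\subsection{A strain-free pocket}

\begin{prop}\label{prop:module}
There is $\nu_*$ with the following property. For $\nu>\nu_*$ and any $s_0$ of type in $J$, there is a continuous family of clusters $\cC_d$, $d\in D=[-1,1]^2$, with background $s_0$ and two pockets $p'_d,p''_d$, such that:

(i) $p'_d$ has type in $J$;

(ii) for some continuous unimodular function $e(d)$, the strain $s''(d)$ of $p''_d$ gives a map $Q^0=e\,s'':D\to\R^2$ with $\pm Q^0_i(d)>0$ whenever $d_i=\pm1$, $i=1,2$.
\end{prop}

\begin{proof}
\textbf{Step I. Pairs.} Consider a background of type $G\in[0.2,0.6]$, with $\nu\geq2$. A rotation of coordinates multiplies the background and all strains by a common unimodular number. So we may assume that the background is $\bar c+i\nu G$. For $0<\kappa<1$, place the strength $\nu G\kappa$ at $1-\kappa$ and the strength $\nu G(1-\kappa)$ at $-\kappa$. This solves \eqref{eq:config}.

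The center of vorticity and the difference of the two points decouple. Their linearizations are those of pockets with strains $\bar c+i\nu G$ and $\bar c+2i\nu G$, both of modulus less than $\nu$. Thus all four eigenvalues have real part $-\frac12$, and the pair is a cluster. Put
$$h(w)=\frac\kappa{w-1+\kappa}+\frac{1-\kappa}{w+\kappa},\qquad\alpha=1+\frac i{2\nu}.$$
A pocket $w$ of the pair and its strain $i\nu Q$ are determined by
\begin{equation}\label{eq:pair}
G\,(w-h(w))=\alpha(w-\bar w),\qquad Q=G\,(1-h'(w))-\alpha .
\end{equation}

\medskip\noindent\textbf{Step II. Real pockets.} The equation $h(w)=w$ has exactly one root in $(-\infty,-\kappa)$. Let $F(\kappa)$ be the value of $1-h'$ there. The strain of this pocket is $\frac12+i\nu(GF-1)$, so its type is $1-|1-GF|$ whenever the type is defined.

As $\kappa\to0$, the root tends to $-1$ and $F\to2$. As $\kappa\to1$, the root is $-\kappa-(1+o(1))\sqrt{(1-\kappa)/2}$ and $F\to4$. For $\kappa=\frac12$, the two points $\pm\sqrt5/2$ are pockets, and $1-h'=\frac52$ at both.

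\medskip\noindent\textbf{Step III. Cancellation of the strain.} First set $\alpha=1$. Let
$$\phi=\tfrac{1+\sqrt5}2,\qquad b=\big(\phi^{-2}-\tfrac14\big)^{1/2},\qquad G_*=1-\tfrac1{\sqrt5}=0.5527\ldots$$
At $\kappa=\frac12$ and $w=ib$ one finds
$$h=-ib\phi^2,\quad h'=-\tfrac\phi2,\quad h''=-2ib\phi^5,\quad\partial_\kappa h=-\phi^2-\tfrac\phi2,\quad\partial_\kappa h'=-2ib\phi^6 .$$
Hence \eqref{eq:pair} holds with $G=G_*$ and $Q=0$. The first equation determines $w$ as a function of $(G,\kappa,\alpha)$ near this point, with $\partial_Gw=2ib/G_*$ and $\partial_\kappa w=G_*\partial_\kappa h$ there. Along this solution,
$$\partial_GQ=1-h'-2ib\,h''=-\tfrac52\phi,\qquad\partial_\kappa Q=-G_*\big(G_*h''\partial_\kappa h+\partial_\kappa h'\big)=-\tfrac45\,ib\phi^3 .$$
The first number is real and the second is imaginary. We can therefore fix $\rho<0.005$ such that, on the square $|G-G_*|\leq\rho$, $|\kappa-\frac12|\leq\rho$:
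\begin{itemize}
\item $|Q|<\frac12$;
\item $\re Q$ has opposite strict signs on the sides $G=G_*\pm\rho$;
\item $\im Q$ has opposite strict signs on the sides $\kappa=\frac12\pm\rho$.
\end{itemize}
These properties persist for $\alpha=1+i/(2\nu)$ and $\nu>\nu_*$, if $\nu_*$ is large.

\medskip\noindent\textbf{Step IV. Three nested pairs.} Let $G\in J$ be the type of $s_0$. For $|\lambda-G_*|\leq\rho$ we have $(2-2\lambda/5)/G\in(2,4)$. By Step II there is a compact interval of values $\kappa_1$ on which
$$\lambda=\tfrac52\big(2-GF(\kappa_1)\big)$$
stays in $[G_*-\rho,G_*+\rho]$ and runs from one endpoint to the other.

The pair with parameter $\kappa_1$ has a pocket of type $2\lambda/5$. Plant in it the pair with parameter $\frac12$, which has two pockets of type $\lambda$. Keep one of them as $p'$. In the other, plant the pair with parameter $\kappa_2\in[\frac12-\rho,\frac12+\rho]$, together with its pocket $p''$ from Step III. If the two planting parameters are chosen small in turn, the types and strains change arbitrarily little, by Lemma~\ref{lem:plant}. A suitable affine parametrization of the rectangle of $(\kappa_1,\kappa_2)$ by $D$ gives (i) and (ii). The factor $e(d)$ accounts for the rotations and for the factor $i$ in the strain $i\nu Q$.
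\end{proof}

\section{Atmospheres of expanding Euler flows}\label{sec:euler}

\subsection{Persistence}

Let $\cS$ be a spiral and let $\nu_0$ lie in its interval. Either $\cS$ is fixed, and we put $\eps=1$ and use the positions as coordinates, or $\cS$ is given by Lemma~\ref{lem:plant} with small $\eps$, and we use scaled coordinates. Let $w_\nu$ denote the coordinates of $\zeta(\nu)$.

We consider solutions $\omega=\sum\omega_j+\vt$ of \eqref{eq:euler} on $[T,T']$, where $1\leq T<T'\leq\infty$ and each summand is transported by the flow. There is one blob $\omega_j$, with center $z_j$ and radius $R_j$, for each vortex of $\cS$. There is one fluid particle $z_j$ for each pocket. We put $U=u[\sum\omega_j]$, and we let $w(t)$ be the coordinates of $z(t)/\sqrt t$.

The term $\vt$, which may be zero, is a \textit{passenger} assigned to one of the pockets. The point of that pocket is denoted by $z_*$, and it is moved by $U$ rather than by the full velocity.

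\begin{prop}\label{prop:persist}
For every $K$ and every small $\eta>0$ there is $\delta>0$, independent of $\eps,T,T'$ and uniform over compact families of spirals, with the following property. Assume that:

(a) $|w(T)-e^{i\theta}w_{\nu_0}|\leq\delta$ for some $\theta$;

(b) at time $T$ each blob has spread at most $K$, and for some $\delta_j\leq\delta$ it satisfies
$$R_j\leq\delta_j\sqrt{|\gamma_j|T},\qquad T\|\omega_j\|_{L^\infty}\leq\delta_j^{-10};$$

(c) $\|\vt\|_{L^1}$ and the differences between the strengths of the blobs and those of $\cS$ are at most $\delta\eps(T/T')^{2/5}$, and $\supp\vt(t)\subset B(z_*(t),\delta\sqrt{\eps T})$ on $[T,T']$.

\noindent Then the spreads stay bounded in terms of $K$ and $\cS$, and
\begin{equation}\label{eq:radius}
R_j(t)\leq\eta\sqrt{|\gamma_j|T}\,(t/T)^{3/10}.
\end{equation}
There are parameters $\theta(t),\nu(t)$, depending smoothly on $w(t)$, such that $|\nu(t)-\nu_0|\leq\eta$ and
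\begin{equation}\label{eq:shadow}
|\nu(t)-\nu(t')|+\big|w(t)-e^{i\theta(t')}(t/t')^{i\nu(t')}w_{\nu(t')}\big|\leq\eta\,(t/T)^{-2/5}\qquad\text{for }t\leq t'.
\end{equation}
Finally, fix $t'$ and let $S(t)$ be the matrix \eqref{eq:S} at the passenger's pocket for the self-similar motion appearing in \eqref{eq:shadow}. Then
\begin{equation}\label{eq:tube}
|\nabla U(t,x)-S(t)|\leq CT^{2/5}t^{-7/5}\qquad\text{for }t\leq t',\ |x-z_*(t)|\leq\delta\sqrt{\eps T}.
\end{equation}
\end{prop}

The proof relies on the following lemma, which is proved in Appendix~\ref{app}.

\begin{lem}[Confinement]\label{lem:confine}
Let a blob $\omega$ of strength $\pm1$ be transported by $u[\omega]+W$ on a time interval starting at $t=1$. Suppose that $W$ is divergence-free on $B(z(t),R(t))$, and that there
$$|\nabla W-S(t)|\leq Kt^{-6/5},\qquad t|S|+t^2|\dot S|\leq K,$$
where $S(t)$ is symmetric and trace-free. For every $\eta>0$ there is $\delta_0(K,\eta)>0$ such that, if
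$$\cE(1)\leq K,\qquad R(1)\leq\delta,\qquad\|\omega\|_{L^\infty}\leq\delta^{-10}$$
for some $\delta\leq\delta_0$, then $R(t)\leq\eta t^{3/10}$ and $\cE(t)\leq C(K)$ on the whole interval.
\end{lem}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:persist}}]
By \eqref{eq:jordan}, every $w$ near the circle $\{e^{i\theta}w_{\nu_0}\}$ can be written smoothly as $e^{i\theta}(w_\nu+y)$, with $y$ in the stable subspace of $\cL=\cL_\nu$. Choose $\delta\ll\eta_1\ll\eta$. We work on the maximal interval on which $|y|+|\nu-\nu_0|\leq\eta$ and \eqref{eq:radius} holds with $\eta_1$ in place of $\eta$.

On this interval, the distance between two members is comparable to $\sqrt{\eps t}$ if both belong to the planted cluster, and to $\sqrt t$ otherwise. Their relative velocity is at most $C/t$ times their distance. The radius of a blob is at most $C\eta_1(t/T)^{-1/5}$ times its distance to any other member.

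\medskip\noindent\textbf{Step I. The radii.} Let $S_j(t)$ be the velocity gradient induced at $z_j$ by point vortices at the other centers. Then $t|S_j|+t^2|\dot S_j|\leq C$. By the preceding remarks and (c),
$$|\nabla u[\omega-\omega_j]-S_j|\leq Ct^{-1}(t/T)^{-1/5}\qquad\text{on }B(z_j,R_j).$$
We rescale time by $T$, and space so that $\omega_j$ has strength $\pm1$. Lemma~\ref{lem:confine} then bounds the spread and gives \eqref{eq:radius} with $\eta_1/2$.

\medskip\noindent\textbf{Step II. The centers.} The velocity of $z_j$ is the average of $u[\omega-\omega_j]$ over the blob. The first moment of each blob about its center vanishes. So replacing the blobs by point vortices causes a relative error which is quadratic in the ratio of radius to distance. This also holds in the scaled coordinates of the planted cluster, because the outer field enters their equations only through its differences across the cluster. With $\sigma=\log(t/T)$ and (c), we obtain
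$$\frac{dw}{d\sigma}=V(w)-\frac w2+E,\qquad|E|\leq C\eta_1e^{-2\sigma/5}.$$
In terms of $\theta,\nu,y$, with primes denoting $\sigma$-derivatives, this reads
$$i(\theta'-\nu)(w_\nu+y)+\nu'\partial_\nu w_\nu+y'=\cL_\nu y+O(|y|^2+|E|).$$
Projecting onto the generalized kernel gives $|\theta'-\nu|+|\nu'|\leq C(|y|^2+|E|)$. Projecting onto the stable subspace, and using a norm adapted to the spectral condition, gives $|y|\leq C\eta_1e^{-2\sigma/5}$. Integration improves the bootstrap assumptions and yields \eqref{eq:shadow}.

Finally, \eqref{eq:tube} follows from the Biot--Savart law. The relative errors caused by the radii, by \eqref{eq:shadow} and by $x-z_*$ are all $O((t/T)^{-2/5})$.
\end{proof}

\subsection{Vorticity stored in a pocket}

The next lemma works in both directions of time. We write $\|\cdot\|_n$ for the norm of $C^{n,1/2}(\R^2)$.

\begin{lem}\label{lem:passenger}
Let $\dot z_*=U(t,z_*)$ on $[T,T']\subset[1,\infty)$, where $U$ is divergence-free and irrotational on $B(z_*(t),2r_0)$. Suppose that $|\nabla U-S(t)|\leq Kt^{-7/5}$ there, and that $\dot M=SM$ has a matrix solution with $|M^{\pm1}|\leq K$. Consider
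\begin{equation}\label{eq:passenger}
\partial_t\vt+(U+u[\vt])\cdot\nabla\vt=0,
\end{equation}
with data given at $t_0\in\{T,T'\}$, supported in $\overline{B(z_*(t_0),r)}$, and satisfying $T'\|\vt\|_{L^\infty}\leq B$.

There is $\Lambda=\Lambda(K,B)\geq1$ such that, if $\Lambda r\leq r_0$, the solution exists on $[T,T']$ and every particle starting in this disc stays within $\Lambda r$ of $z_*$. Moreover, $T'\|\vt(t)\|_n$ is bounded in terms of $K,B,r_0,n$ and $T'\|\vt(t_0)\|_n$ only.
\end{lem}

\begin{proof}
In the variable $y=M^{-1}(x-z_*)$, the function $\Theta=T'\vt$ is transported by $v_1+v_2$, where
$$v_1=M^{-1}\big(U(z_*+My)-U(z_*)-SMy\big),\qquad v_2=\frac1{T'}M^{-1}u[\Theta\circ M^{-1}](My).$$
If the particles under consideration lie in $|y|\leq Y$, then $|v_1|+|v_2|\leq C(t^{-7/5}+1/T')Y$ there. Since $\int_T^{T'}(t^{-7/5}+1/T')\,dt\leq4$, Gronwall's inequality gives $\Lambda$.

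Interior estimates for harmonic functions give $\|v_1\|_{C^k}\leq C_kt^{-7/5}$ on $|My|\leq r_0$. The usual potential estimates give
$$T'\|\nabla v_2\|_{L^\infty}\leq C\log(e+\|\Theta\|_0),\qquad T'\|\nabla v_2\|_k\leq C_k\|\Theta\|_k .$$
The standard H\"older estimates for transport, with the same integrable time weight, now bound $\|\Theta\|_0$ and then the higher norms.
\end{proof}

\section{Small scales near an almost isolated vortex}\label{sec:eye}

\begin{prop}\label{prop:eye}
There are $c_0>0$ and a family $\omega^a$, $0<a\ll1$, bounded in every $C^k$ and supported in $B(0,2)$, with $0\leq\omega^a\leq1$ and $\int\omega^a\geq1$, which has the following property. Fix $K$. Let $W(\tau,x)$ be divergence-free on $B(0,3)$, with $W(\tau,0)=0$ and $|\nabla W|\leq Ka^2$. If $a$ is small enough, the solution of
$$\partial_\tau\omega+(u[\omega]+W)\cdot\nabla\omega=0,\qquad\omega(0)=\omega^a,$$
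stays supported in $B(0,2)$ for $\tau\leq\tau_*:=a^{-9/10}$. At time $\tau_*/2$ it takes the values $a^4$ and $0$ at two points whose distance is at most $\exp(-c_0a^{-2/5})$.
\end{prop}

\begin{proof}
\textbf{Step I. A Kelvin wave.} We use polar coordinates $(r,\theta)$. Let $\bar\omega=F(r^2/2)$ be smooth, equal to $1$ for $r\leq1-\sigma$, equal to $0$ for $r\geq1$, and strictly decreasing in between. Its angular velocity is $\Omega(r)=r^{-2}\int_0^r\bar\omega(r')r'\,dr'$. Let $dm=-\bar\omega'(r)\,dr$, a probability measure, and consider on $L^2(m)$ the self-adjoint operator
$$\xi\mapsto\Omega\xi-\Psi,\qquad\Psi(r)=\frac14\int\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^2\xi(r')\,dm(r').$$
It differs by $O(\sigma)$ in norm from $\frac12-\frac14\Pi$, where $\Pi$ is the projection onto constants. For a small fixed $\sigma$, it therefore has an eigenvalue $\Omega_0$ close to $\frac14$, with eigenfunction $\xi$ close to $1$.

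We have $\Omega(r_c)=\Omega_0$ at a radius $r_c$ close to $\sqrt2$. Extend $\xi$ by $\xi=\Psi/(\Omega-\Omega_0)$ to $r\leq5/4$, and cut it off smoothly beyond. The stream function of $r^{-1}\bar\omega'\xi\cos2\theta$ is $-\Psi\cos2\theta$, so $\xi\cos2\theta$ is smooth by elliptic regularity. For $r\geq1$ we have $\Psi=\beta r^{-2}$ with $\beta>0$.

From now on we work in the frame rotating with angular velocity $\Omega_0$. Put
$$P=\tfrac12r^2+a\xi(r)\cos2\theta,\qquad U_a=u[F(P)]-i\Omega_0x .$$
Up to $O(a^2)$ in $C^1$, the field $U_a$ is the rotation with angular velocity $\Omega-\Omega_0$ plus the field with stream function $-a\Psi\cos2\theta$. The latter has radial component $2ar^{-1}\Psi\sin2\theta$. The eigenvalue equation therefore gives
\begin{equation}\label{eq:almost}
|U_a\cdot\nabla P|\leq Ca^2\qquad\text{for }r\leq5/4.
\end{equation}

Let $y_0>0$ be a small absolute constant and put $\varphi=\theta-\pi/2$. Fix a smooth function $0\leq\chi\leq1$ supported in $|r-r_c|\leq\frac1{20}$. We require $\chi=1$ near the arc $\{r=r_c,\ y_0/2\leq\varphi\leq2y_0\}$ and $\chi=0$ for $-2y_0\leq\varphi\leq0$. Define
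$$\omega^a=F(P)+a^4\chi .$$

\medskip\noindent\textbf{Step II. The wave survives.} Let $F(P)+f$ and $g$ be the two summands of $\omega^a$, transported by the flow. We assume that their supports lie in $r\leq5/4$ and $r\leq2$, respectively, and we will improve this.

We use a convexity argument of Arnold type. Let $H(0)=0$ and $H'=-F^{-1}$ on $(0,1)$. Since $F$ is Lipschitz, $H$ is uniformly convex on $[0,1]$, and $-P$ is a subgradient of $H$ at $F(P)$. The function $F(P)+f$ is a rearrangement of $F(P)$, so the integrals of $H$ agree. Hence
$$\mathcal J:=\int Pf\geq C^{-1}\|f\|_{L^2}^2 .$$
The field $F(P)\nabla P$ is the gradient of a compactly supported function, and therefore
$$\frac{d\mathcal J}{d\tau}=\int f\,\nabla P\cdot\big(U_a+u[f]+u[g]+W\big).$$
When the term containing $u[f]$ is symmetrized, the part $r^2/2$ of $P$ drops out, and what remains is at most $Ca\|f\|_{L^1}^2$. Together with \eqref{eq:almost}, this gives $d\mathcal J/d\tau\leq Ca\mathcal J+Ca^2\sqrt{\mathcal J}$. Thus
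$$\|f(\tau)\|_{L^2}\leq Ca^2\tau\leq Ca^{11/10}\qquad\text{for }\tau\leq\tau_*.$$
As $|f|\leq1$, it follows that $\|u[f]\|_{L^\infty}\leq C\|f\|_{L^{11/5}}\leq Ca$. All radial velocities are then $O(a)$, so particles move radially by $O(a^{1/10})$. This improves the assumption on the supports.

\medskip\noindent\textbf{Step III. The cat's eye.} Near $r=r_c$, the field $u[f]+W$ is $O(a^{11/10})$ in $C^1$. Apart from the contribution of $u[g]$, the particles there satisfy
$$\dot r=-2a\beta r^{-3}\sin2\varphi+O(a^{11/10}),\qquad\dot\varphi=\Omega(r)-\Omega_0+O(a),$$
with the errors measured in $C^1$. Put
$$k^2=4\beta|\Omega'(r_c)|r_c^{-3},\qquad s=k\sqrt a\,\tau,\qquad\rho=\frac{\Omega'(r_c)(r-r_c)}{k\sqrt a},\qquad y_\pm=\frac{\varphi\pm\rho}2 .$$
As $a\to0$, the system converges in $C^1$ on bounded sets to $d\varphi/ds=\rho$, $d\rho/ds=\frac12\sin2\varphi$.

The field $u[g]$ is bounded and log-Lipschitz, with constants $O(a^4)$. In the new variables it has size $O(a^3)$, and its increment between $y$ and $\tilde y$ is at most $Ca^2(|y-\tilde y|+e^{-1/a})$. We use the maximum norm for $y=(y_+,y_-)$. On the square $|y|\leq y_0$, the full system takes the form
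$$\frac{dy_\pm}{ds}=\pm y_\pm+N_\pm(s,y),\qquad|N|\leq\frac{y_0}{10},\qquad|N(s,y)-N(s,\tilde y)|\leq\frac{|y-\tilde y|+e^{-1/a}}{10},$$
for $0\leq s\leq L:=ka^{-2/5}$.

Particles leave the square only through the sides $y_+=\pm y_0$, and they do so transversally. The endpoints of each of the two segments $\{y_-=\pm y_0,\ |y_+|\leq y_0/2\}$ leave through opposite sides. By connectedness, each segment contains a particle which stays in the square for $0\leq s\leq L$. By the choice of $\chi$, one of these particles carries the vorticity $a^4$ and the other carries $0$.

Let $\Delta(s)$ be their difference, and let $X=\sup_s|\Delta(s)|/(e^{-s/2}+e^{-(L-s)/2})$. Integrating $\Delta_-$ from $0$ and $\Delta_+$ from $L$ gives $X\leq2y_0+(X+1)/5$. Hence $X\leq1$ and $|\Delta(L/2)|\leq2e^{-L/4}$. This proves the proposition with $c_0=k/5$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

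\begin{defn}
A pair $(\omega^0,x_0)$, with $\omega^0\in C_c^\infty(\R^2)$ and $x_0\notin\supp\omega^0$, is admissible if there are a spiral with exactly one pocket and a value $\nu_0>\nu_*$ such that:

(i) the pocket has type in $J$ at $\nu_0$, and $\omega^0$ is a sum of disjointly supported blobs with the strengths of the vortices;

(ii) for the solution with data $\omega^0$ at $t=1$, the spreads of the blobs are bounded and their radii are $O(t^{3/10})$;

(iii) if $z(t)$ consists of the centers and of the trajectory of $x_0$, then the distance from $z(t)/\sqrt t$ to $\{e^{i\theta}\zeta(\nu_0):\theta\in\R\}$ tends to $0$.
\end{defn}

Admissible pairs exist. Indeed, place small radial bumps at the vortices of Proposition~\ref{prop:triple}, let $x_0$ be the pocket, and apply Proposition~\ref{prop:persist} with $T=1$ and $T'=\infty$.

\begin{prop}\label{prop:step}
Let $(\omega^0,x_0)$ be admissible, $n\geq1$ and $\varkappa>0$. There is an admissible pair $(\tilde\omega^0,\tilde x_0)$ with
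$$\|\tilde\omega^0-\omega^0\|_n<\varkappa,\qquad|\tilde x_0-x_0|<\varkappa,\qquad\supp\tilde\omega^0\subset\supp\omega^0\cup B(x_0,\varkappa),$$
whose solution satisfies, for some $t\geq n+4$ and some points $x,y$,
\begin{equation}\label{eq:event}
|\tilde\omega(t,x)-\tilde\omega(t,y)|>2t^{-2},\qquad|x-y|\leq\exp(-nt^{1/15}).
\end{equation}
\end{prop}

\begin{proof}
We will choose times $T_0\ll T_1\ll T_2$, in this order. A cluster will emerge from the pocket at time $T_1$, and a rescaled copy of $\omega^a$ will emerge from its strain-free pocket at time $T_2$. Even a tiny change of the data may alter the internal motion of the old blobs completely. For this reason the new data are found by a fixed point argument.

\medskip\noindent\textbf{Step I. The cluster.} Let $\cS$ and $\nu_0$ belong to $(\omega^0,x_0)$. Let $\cC_d$ be the clusters of Proposition~\ref{prop:module} for the pocket of $\cS$, and let $\cS_d$ be the spiral obtained by planting $\cC_d$ with parameter $\eps$. Let $Q(d,\nu)$ be $e(d)$ times the strain of the pocket $p''$ in $\cS_d$.

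Choose $q>0$ such that $\pm Q_i^0(d)>q$ when $d_i=\pm1$. Fix $\eta>0$ such that, for $|\nu-\nu_0|\leq2\eta$, all $d\in D$ and all small $\eps$,
\begin{equation}\label{eq:margin}
\nu>\nu_*,\qquad p'\text{ has type in a fixed compact subset of }J,\qquad|Q(d,\nu)-Q^0(d)|\leq q .
\end{equation}
Let $\delta\leq1$ be given by Proposition~\ref{prop:persist} for $\cS_d$, this $\eta$, and a constant $K$. We take $K$ larger than the spread of a fixed radial bump. We also take it larger than the bound which Proposition~\ref{prop:persist}, applied to $\cS$, gives for blobs whose spreads are initially at most $1$ above those in the definition of admissibility.

Let $m_d$ be a sum of dilates of this bump, with the centers and strengths of the vortices of $\cC_d$. Their common radius is so small that (b) holds with $T=1$. Choose $L$ such that $B(0,L-1)$ contains $\supp m_d$, $p'_d$ and $p''_d$ for all $d$. Put $B=1+\max_d\|m_d\|_{L^\infty}$.

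\medskip\noindent\textbf{Step II. The interval $[1,T_1]$.} Choose $T_0$ so large that, at time $T_0$, the given solution satisfies (a) and (b) of Proposition~\ref{prop:persist} strictly, for $\cS$ and an accuracy $\eta'\ll\delta$. This is possible by admissibility, with $\delta_j=CT_0^{-1/5}$.

We perturb $\omega^0$ in two ways. We multiply the first blob by a constant $1+O(1/T_1)$, specified below. We also add a passenger $\vt_0$, supported near $x_0$, with $\|\vt_0\|_{L^\infty}\leq B/T_1$. Let $U$ be the velocity of the old blobs in the perturbed solution, and let $z_*$ be the trajectory of $U$ starting from $x_0$.

As $T_1\to\infty$, the perturbed flow converges to the given one on $[1,T_0]$. So there is $r_0\in(0,\varkappa)$, independent of $T_1$, such that $B(z_*,3r_0)$ avoids the blobs on $[1,T_0]$. After decreasing $r_0$, Proposition~\ref{prop:persist} applies from $T_0$ on, for as long as $t\leq T_1$ and the passenger stays within $r_0$ of $z_*$. The size condition in (c) holds because $1/T_1\ll T_1^{-2/5}$. By \eqref{eq:tube} and the boundedness of the propagator of \eqref{eq:S}, the field $U$ then satisfies the hypotheses of Lemma~\ref{lem:passenger}, with $S=0$ on $[1,T_0]$. The constants are independent of $T_1$ and of the perturbation.

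Let $\Lambda$ be the constant of that lemma. Fix $\ell>0$ with $\Lambda^2L\ell<r_0$, and put $\eps=\ell^2/T_1$. With $B_0$ to be chosen, define
$$\cK_0=\big\{\vt_0:\ \supp\vt_0\subset\overline{B(x_0,\Lambda L\ell)},\ \ T_1\|\vt_0\|_{L^\infty}\leq B,\ \ T_1\|\vt_0\|_n\leq B_0\big\}.$$
For $\vt_0\in\cK_0$, Lemma~\ref{lem:passenger} keeps the passenger strictly within $r_0$ of $z_*$. Hence all the estimates above hold up to time $T_1$. With $\theta=\theta(T_1)$, put
$$x'=z_*(T_1)+\ell e^{i\theta}p'_d,\qquad x''=z_*(T_1)+\ell e^{i\theta}p''_d .$$
Let $\vt_1$ be any function supported in $B(0,\delta\ell)$ with $T_1\|\vt_1\|_n\leq1$. Keeping the field $U$ just obtained, solve \eqref{eq:passenger} \textit{backward} from
\begin{equation}\label{eq:T1}
\vt(T_1,x)=\frac1{T_1}\,m_d\Big(\frac{x-z_*(T_1)}{\ell e^{i\theta}}\Big)+\vt_1(x-x'').
\end{equation}
Call the value at time $1$ of this solution $\cT_0(d,\vt_0,\vt_1)$. By Lemma~\ref{lem:passenger}, it belongs to $\cK_0$ for a suitable $B_0$ independent of $T_1$.

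If $\cT_0(d,\vt_0,\vt_1)=\vt_0$, then by uniqueness the actual passenger satisfies \eqref{eq:T1}. In that case we regard the bumps in \eqref{eq:T1} as new blobs, and $x',x''$ as the points of the two pockets of $\cS_d$. The bumps have $\eps$ times the strengths of $\cC_d$, and $\ell=\sqrt{\eps T_1}$. Hence (a) and (b) hold for $\cS_d$ at time $T_1$, provided $T_1$ is large. For the old blobs this follows from $\eta'\ll\delta$ and \eqref{eq:radius}, with $\delta_j=CT_1^{-1/5}$.

We now fix $T_1$, so large that in addition the whole perturbation of $\omega^0$ has norm less than $\varkappa$. All later constants may depend on $T_1$.

\medskip\noindent\textbf{Step III. The interval $[T_1,T_2]$.} Assume that $\cT_0(d,\vt_0,\vt_1)=\vt_0$. We repeat Step II for $\cS_d$, with the passenger $\vt_1(\cdot-x'')$. Let $U''$ be the velocity of the old and new blobs, and let $z''$ be its trajectory starting from $x''$ at time $T_1$.

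By \eqref{eq:tube}, Lemma~\ref{lem:passenger} applies with the radius $r_1=\delta\ell/2$, with $B=1$, and with a constant $\Lambda_1$ independent of $T_2$ and of $(d,\vt_0,\vt_1)$. Fix $\ell_1>0$ with $3\Lambda_1^2\ell_1<r_1$, and define
$$\cK_1=\big\{\vt_1:\ \supp\vt_1\subset\overline{B(0,2\Lambda_1\ell_1)},\ \ T_2\|\vt_1\|_{L^\infty}\leq1,\ \ T_2\|\vt_1\|_n\leq B_1\big\}.$$
For $\vt_1\in\cK_1$ and large $T_2$, the passenger stays within $r_1$ of $z''$, and Proposition~\ref{prop:persist} holds on $[T_1,T_2]$. Put $a=T_2^{-1/5}$ and solve \eqref{eq:passenger} backward in the field $U''$ from
\begin{equation}\label{eq:T2}
\vt(T_2,x)=\frac1{T_2}\,\omega^a\Big(\frac{x-z''(T_2)}{\ell_1}\Big).
\end{equation}
Set $\cT_1(d,\vt_0,\vt_1)=\vt(T_1,\cdot+x'')$. It belongs to $\cK_1$ for a suitable $B_1$ independent of $T_2$. We require $T_2\geq B_1T_1$, so that every element of $\cK_1$ is allowed in \eqref{eq:T1}.

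The constant multiplying the first blob can now be specified. It is the one for which \eqref{eq:virial} holds for the old blobs, the new blobs and the blob \eqref{eq:T2} together. It depends continuously on $d$ and equals $1+O(1/T_1)$. The resulting strength differs from that in $\cS_d$ by $O(1/T_2)$, as needed for (c).

\medskip\noindent\textbf{Step IV. The fixed point.} With the uniform norm on functions, $\cK=D\times\cK_0\times\cK_1$ is compact and convex. By continuous dependence on bounded time intervals, $\cT_0:\cK\to\cK_0$ is continuous. For the same reason, the maps
$$\cT_1\in\cK_1\qquad\text{and}\qquad E=Q(d,\nu(T_2))-Q^0(d)\in\overline{B(0,q)}$$
are continuous on the closed set $\mathcal Z=\{\cT_0=\vt_0\}\subset\cK$.

Dugundji's theorem \cite{Du} states that a continuous map from a closed subset of a metric space into a convex subset of a normed space extends continuously to the whole space, with values in the same convex set. We extend $\cT_1$ and $E$ to $\cK$ in this way. Let $\Pi_D$ be the nearest-point projection onto $D$. By Schauder's theorem, the map
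$$(d,\vt_0,\vt_1)\mapsto\big(\Pi_D(d-Q^0(d)-E),\ \cT_0,\ \cT_1\big)$$
has a fixed point. This point lies in $\mathcal Z$, so $\cT_1$ and $E$ have their original meaning there. By the choice of $q$, we cannot have $d_i=\pm1$. Hence $d$ is an interior point of $D$, and
\begin{equation}\label{eq:calm}
Q(d,\nu(T_2))=0 .
\end{equation}

Let $\tilde\omega^0$ be the corresponding initial vorticity. Its solution satisfies both \eqref{eq:T1} and \eqref{eq:T2}. The functions $\vt_1$ and $\vt_0$ are $C^\infty$, because they arise in turn from smooth terminal data and external fields which are smooth in space. Let $\tilde x_0$ be the initial position of the particle which is at $x'$ at time $T_1$. It lies outside $\supp\tilde\omega^0$, and $|\tilde x_0-x_0|\leq\Lambda L\ell<\varkappa$ by Lemma~\ref{lem:passenger}.

\medskip\noindent\textbf{Step V. Growth.} Put $T_3=T_2(1+a^{-9/10})\leq2T_2^{59/50}$. Since $1/T_2\ll T_3^{-2/5}$, Proposition~\ref{prop:persist} continues to apply for $t\leq T_3$ as long as the passenger stays within $r_1$ of $z''$. By \eqref{eq:shadow} and \eqref{eq:calm}, we have $|Q(d,\nu(t))|\leq CT_2^{-2/5}$ for such $t\geq T_2$. Taking $t'=t$ in \eqref{eq:tube} gives
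$$T_2|\nabla U''|\leq CT_2^{-2/5}=Ca^2\qquad\text{on }B(z''(t),3\ell_1).$$
In the variables $(t-T_2)/T_2$ and $(x-z''(t))/\ell_1$, this is the situation of Proposition~\ref{prop:eye}. That proposition keeps the passenger in $B(z'',2\ell_1)$, so the estimates hold up to $T_3$.

At $t=(T_2+T_3)/2$ it provides two points whose vorticities differ by $a^4/T_2=T_2^{-9/5}$ and whose distance is at most $\ell_1\exp(-c_0T_2^{2/25})$. Since $\frac{59}{50}\cdot\frac1{15}<\frac2{25}$, we obtain \eqref{eq:event} for large $T_2$.

\medskip\noindent\textbf{Step VI. The new pair is admissible.} At time $T_3$ we regard the passenger as one more blob. Its strength $\eps_1$ is comparable to $1/T_2$, and its spread is bounded independently of $T_2$. A single vortex of strength $1$ at the origin is a cluster for every background with $|s_0|<\nu$. We plant it, with parameter $\eps_1$, in the pocket $p''$ of $\cS_d$, near the value $\nu(T_3)$. The resulting spiral has exactly the strengths of our blobs, and $p'$ is its only pocket.

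The pairs $(d,\nu(T_3))$ range over a compact set. So the threshold in Proposition~\ref{prop:persist} for this spiral is independent of $T_2$. We check the hypotheses at $T=T_3$, with $T'=\infty$ and no passenger. Condition (a) holds for large $T_2$, by \eqref{eq:shadow} and Lemma~\ref{lem:plant}. Condition (b) holds for the earlier blobs with $\delta_j=CT_3^{-1/5}$, by \eqref{eq:radius}. It holds for the last blob with $\delta_j=C(T_2/T_3)^{1/2}$, since its radius is at most $4\ell_1$ and its amplitude is at most $1/T_2$. Proposition~\ref{prop:persist}, with a sufficiently small accuracy, and \eqref{eq:margin} show that $(\tilde\omega^0,\tilde x_0)$ is admissible.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Start from any admissible pair and apply Proposition~\ref{prop:step} with $n=1,2,\dots$ and $\varkappa_n\leq2^{-n}$. The marked points form a Cauchy sequence, so all supports lie in one disc. The data converge in every $C^k$ to some $\omega_0\in C_c^\infty(\R^2)$.

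The first inequality in \eqref{eq:event} is strict and concerns a fixed time and two fixed points. It therefore persists under changes of the data which are small in $C^1$ and supported in this disc. If each $\varkappa_n$ is chosen small enough in terms of the earlier steps, the solution with data $\omega_0$ satisfies \eqref{eq:event} for every $n$. Shifting the initial time from $1$ to $0$, and using $2t^{-2}\geq(t-1)^{-2}$ for $t\geq4$, completes the proof.
\end{proof}

\section{Open problems}\label{sec:open}

We close with three questions which the construction does not answer.

\begin{enumerate}
\item \textbf{Exponential growth.} The exponent $1/15$ is not optimized. However, each episode uses a weaker vortex than the one before, so the method does not reach an exponential rate for $C_c^\infty$ data.

\item \textbf{Growth at all large times.} Our episodes are widely separated. It would be interesting to make them overlap and obtain a superpolynomial lower bound for every large $t$.

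\item \textbf{Zero circulation and the torus.} Condition \eqref{eq:virial} forces $\int\omega_0\neq0$, so our velocity decays like $|x|^{-1}$ and is not square integrable. The proof gives no information on compactly supported data of zero circulation, nor on the torus, where there is no room to expand.
\end{enumerate}

\appendix
\section{Proof of Lemma~\ref{lem:confine}}\label{app}

We may assume that $\eta$ is small in terms of $K$. We work on the maximal interval on which $R\leq\eta t^{3/10}$, with the origin placed at $z(t)$. The probability density $\mu$ is then transported by $u+Sx+v$, where
$$u=\mathsf K*\mu,\qquad\mathsf K(x)=\pm\frac{ix}{|x|^2},\qquad\int v\mu=0,\qquad|\nabla v|\leq Kt^{-6/5}.$$
With $I_k=\int|x|^k\mu$, it follows that $|v(x)|\leq Kt^{-6/5}(|x|+I_1)$. Since $S$ is trace-free, there is a quadratic form $q(t,x)$ with
\begin{equation}\label{eq:q}
\mathsf K(x)\cdot\nabla q=\frac{x\cdot Sx}{|x|^2},\qquad t|q|+t^2|\partial_tq|\leq C|x|^2 .
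\end{equation}
For any smooth $\varphi$ we will use the symmetrization
$$\int u\cdot\nabla\varphi\,\mu=\frac12\iint H_\varphi\,\mu(x)\mu(y),\qquad H_\varphi(x,y)=\mathsf K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big).$$

\medskip\noindent$\blacktriangleright$ \textit{(Claim 1) We have $\cE\leq C$, and $I_1\leq\alpha I_2^{1/2}+C_\alpha\delta$ for every $\alpha>0$.}

\medskip
The self-induced velocity conserves $\cE$, so
$$\dot\cE=\iint\frac{(x-y)\cdot S(x-y)}{|x-y|^2}\,\mu(x)\mu(y)+O(t^{-6/5}).$$
By \eqref{eq:q} and symmetrization, the double integral equals $2\frac d{dt}\int q\mu+O(R^2t^{-2})$. The errors are integrable in time and $\int q\mu$ is bounded. Hence $\cE\leq C$.

Let $\varrho=\|\mu\|_{L^\infty}^{-1/2}$, so that $\varrho\leq\sqrt\pi\,\delta$. The negative part of the integrand of $\cE$ contributes at most $\pi/2$. Thus, for $\Lambda\geq2$, the set $\{|x-y|>\Lambda\varrho\}$ has $\mu\otimes\mu$-measure at most $C/\log\Lambda$. Since $\int x\mu=0$,
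$$I_1\leq\iint|x-y|\,\mu(x)\mu(y)\leq\Lambda\varrho+C\Big(\frac{I_2}{\log\Lambda}\Big)^{1/2}.$$
Taking $\Lambda$ large proves the claim.

\medskip\noindent$\blacktriangleright$ \textit{(Claim 2) For $k=2,6,10,\dots,82$, we have $I_k\leq C\delta^{(k+2)/2}t^{a_k}$, where $a_k=\frac1{20}+\frac{21}{80}(k-2)$.}

\medskip
Let $\varphi_k=|x|^k(1-kq)$ and $J_k=\int\varphi_k\mu$. As $\eta$ is small, $\frac12I_k\leq J_k\leq2I_k$. By \eqref{eq:q}, the leading effect of the strain cancels:
\begin{equation}\label{eq:cancel}
\partial_t\varphi_k+(\mathsf K(x)+Sx)\cdot\nabla\varphi_k=O(|x|^{k+2}t^{-2})=O(|x|^kt^{-7/5}).
\end{equation}
The field $v$ contributes $O(t^{-6/5}I_k)$ to $\dot J_k$. It remains to estimate $\int(u-\mathsf K)\cdot\nabla\varphi_k\,\mu$. In the following kernel bounds we assume $|y|\leq|x|$, by symmetry. They follow from Taylor's formula if $|y|\leq|x|/2$, and from the size of each term otherwise.

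For $\varphi=|x|^kq$ we have
$$|H_\varphi(x,y)-H_\varphi(x,0)-H_\varphi(0,y)|\leq Ct^{-1}|y||x|^{k-1}.$$
So this part contributes at most $Ct^{-1}I_1I_{k-1}$. By Claim 1 and the inequalities of H\"older and Young, this is at most $I_k/(40t)+C\delta^k/t$.

For $\varphi=|x|^k$ we have $H_\varphi(x,0)=0$, and $H_\varphi\equiv0$ if $k=2$. For $k\geq6$, put $A(x,y)=y\cdot\nabla_yH_\varphi(x,0)$. It has zero integral against $\mu(y)$, and
$$|H_\varphi(x,y)-A(x,y)-A(y,x)|\leq C|y|^2|x|^{k-4}.$$
So this part contributes at most $CI_2I_{k-4}$. Altogether,
$$\dot J_k\leq\Big(\frac1{20t}+Ct^{-6/5}\Big)J_k+\frac{C\delta^k}t+CI_2I_{k-4},$$
where the last term is absent for $k=2$. Gronwall's inequality and induction on $k$ prove the claim.

\medskip\noindent$\blacktriangleright$ \textit{(Claim 3) If $\delta$ is small, then $R\leq\frac\eta2t^{3/10}$.}

\medskip
Let $0<\eta'<\eta$ and consider a point of the support with $|x|\geq\eta't^{3/10}$. By Claim 2 with $k=82$, the mass $m$ of $\mu$ outside $B(0,|x|/2)$ is at most $C_{\eta'}\delta^{42}t^{-3}$. Expanding $\mathsf K(x-y)$ inside this disc and using $\int y\mu=0$, we obtain
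$$|u(x)-\mathsf K(x)|\leq\frac{CI_2}{|x|^3}+C\big(m\|\mu\|_{L^\infty}\big)^{1/2}\leq C_{\eta'}\delta^2t^{-17/20}.$$
If $\delta\leq\eta'$ is small in terms of $\eta'$, the right side is at most $|x|t^{-11/10}$, and also $I_1\leq|x|$. By \eqref{eq:cancel}, every particle of the support then satisfies
$$\frac d{dt}\varphi_2(t,x(t))\leq Ct^{-11/10}\varphi_2(t,x(t))\qquad\text{whenever }|x(t)|\geq\eta't^{3/10},$$
with $C$ independent of $\eta'$. Integrating from the last time at which $|x|=\eta't^{3/10}$ gives $R\leq C\eta't^{3/10}$. We choose $\eta'=\eta/(2C)$. This proves the claim, so the maximal interval is the whole interval, and the lemma follows. \qed

\end{document}
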